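\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\FN}{F_N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\inv}{^{-1}}
\newcommand{\iq}{\operatorname{ind}_{\CQ}}
\def\bar{\overline}
\def\tilde{\widetilde}
\def\hat{\widehat}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmmain}{Theorem~\ref{thm:main}}
\newtheorem*{thmindex}{Theorem~\ref{thm:index}}
\newtheorem*{corfree}{Corollary~\ref{cor:free}}

\numberwithin{equation}{section}

\begin{document}
\title{From laminations to Kleinian groups: a converse to the Cannon--Thurston theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
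  Let $G$ be a hyperbolic group acting on $S^2$ as a purely loxodromic
  convergence group, cocompactly on its ordinary set $O$. Suppose that
  there is a continuous equivariant map $\CQ:\partial G\to S^2$. We
  show that the $\CQ$-index of the action equals
  $2\chi(O/G)-4\chi(G)$, and that the action is topologically conjugate
  to that of a Kleinian group. The second statement uses Cannon's
  conjecture, whose proof was recently announced, only when $G$ is not
  assumed to be cubulated.

  Together with Mj's theorem, this characterizes the finitely
  generated purely loxodromic Kleinian groups, including the
  geometrically infinite ones, among groups of homeomorphisms of the
  sphere. For the free group $\FN$, it identifies the ending
  laminations of handlebodies as the laminations without periodic
  leaves whose quotient is an oriented sphere.
\end{abstract}

\maketitle

\tableofcontents

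\section{Introduction}

A degenerate action of a hyperbolic group $G$ often comes with an
equivariant map $\CQ$ from the boundary $\partial G$ to a compact
space. For the free group $\FN$ acting on a very small $\R$-tree with
dense orbits, this is the map of Levitt and Lustig \cite{ll}. For a
Kleinian group it is the Cannon--Thurston map \cite{ct,mj}. In both
cases the pairs of points with the same image form a lamination, the
dual lamination of the action \cite{chl}. Coulbois and Hilion
\cite{ch} measured its singularities by the $\CQ$-index, and bounded
the $\CQ$-index of a tree by $2N-2$.

These results start from a geometry and describe its lamination. This
article goes in the other direction. We start from a continuous
equivariant map to the $2$-sphere, with no metric and no lamination on
a surface, and we recover the geometry. Our main result is the
following; the terms are defined in Section~\ref{sec:def}.

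\begin{thmmain}
  Let $G$ be a finitely generated, non-elementary, purely loxodromic
  convergence group of $S^2$, with ordinary set $O$. Then $G$ is
  topologically conjugate to a Kleinian group if and only if
  \begin{enumerate}
  \item $G$ is hyperbolic and cubulated,
  \item $O/G$ is compact (possibly empty), and
  \item there is a continuous equivariant map $\CQ:\partial G\to S^2$.
  \end{enumerate}
  Cannon's conjecture implies that the word ``cubulated'' can be
  deleted.
\end{thmmain}

Necessity is known, and its deepest part, condition (3), is Mj's
theorem \cite{mj}. What we prove is sufficiency. A proof of Cannon's
conjecture has appeared in the preprint \cite{cannon}. We use it only
for the last sentence of the theorem.

For free groups the theorem recognizes ending laminations from the
topology of their quotient.

\begin{corfree}
  Let $\sim$ be a closed $\FN$-invariant equivalence relation on
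  $\partial\FN$, $N\geq2$, which does not identify the two fixed
  points of any non-trivial element. The following are equivalent:
  \begin{enumerate}
  \item $\partial\FN/{\sim}$ is a $2$-sphere on which $\FN$ preserves
    the orientation;
  \item $\sim$ is generated by the ending lamination of a degenerate
    handlebody group without parabolics.
  \end{enumerate}
  In that case the $\CQ$-index equals $4N-4$.
\end{corfree}

It also follows that the sphere of a purely loxodromic Kleinian group
of the first kind has no proper purely loxodromic quotient which is
again a sphere (Corollary~\ref{cor:rigid}).

\subsection{Degenerate Kleinian groups}

Let $M$ be a handlebody, and let $\lambda$ be a minimal filling
lamination of $\partial M$ in the Masur domain. It is the ending
lamination of a free Kleinian group whose limit set is the whole sphere
\cite{ns,ohshika}. By \cite{mj}, this sphere is obtained from
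$\partial\FN$ by identifying the ends of each leaf of $\lambda$. A
complementary $k$-gon of $\lambda$ gives a point with $k$ pre-images,
and the sum of the numbers $k-2$ is $-2\chi(\partial M)=4N-4$. An arc
transverse to $\lambda$ gives an arc of multiple points in the sphere.

Our task is to rebuild this picture from the map $\CQ$. At the outset
we do not know that its fibres are finite, nor that $G$ is the
fundamental group of a $3$-manifold.

\subsection{Convergence groups}

Gehring and Martin \cite{gm} introduced convergence groups to describe
the topological dynamics of Kleinian groups. Martin and Skora
\cite[Conjecture~6.2]{ms} conjectured that every convergence group of
$S^2$ is covered by a Kleinian group, that is, is a quotient of one by
a cellular map. Cannon's conjecture is the case where the action on
triples is cocompact.

The closest earlier results concern geometrically finite actions.
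Markovic \cite{markovic} proved Cannon's conjecture for cubulated
groups. Ha\"issinsky \cite{haissinsky} treated cubulated hyperbolic
groups with planar boundary, and uniformized convex cocompact
convergence actions of conformal dimension less than $2$. Relatively
hyperbolic versions are in \cite{hpw,hw}. In Theorem~\ref{thm:main} the
convex cocompact case is the case where $\CQ$ is injective. The new case
is the other one.

Two further works are close in spirit. Otal \cite{otal} used planarity
to recognize the finite families of periodic leaves of $\FN$ which lie
on the boundary of a handlebody. Calegari and Loukidou \cite{cl}
studied sphere-filling curves that map intervals to discs, and the
laminations which they determine.

We do not treat groups with torsion or with parabolic elements.

\subsection{The $\CQ$-index of an action on the sphere}

Following \cite{ch}, we set
\[
\iq(G)=\sum_{[p]\in S^2/G}\max\bigl(0,\#\CQ\inv(p)-2\bigr).
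\]
No term for stabilizers is needed, because multiple points have trivial
stabilizers. For trees the index satisfies an inequality, which was
applied to Cannon--Thurston maps of free-by-cyclic groups in \cite{kl}.
On the sphere it satisfies an equality. The next theorem uses neither
cubulation nor Cannon's conjecture.

\begin{thmindex}
  Let $G$ be a hyperbolic, non-elementary, purely loxodromic
  convergence group of $S^2$ satisfying conditions (2) and (3) above.
  Then $G$ is the fundamental group of an aspherical oriented
  Poincar\'e pair of dimension $3$, with boundary $O/G\sqcup\Sigma$,
  where $\Sigma$ is a closed surface, possibly empty or disconnected.
  Moreover
  \[
  \iq(G)=-2\chi(\Sigma)=2\chi(O/G)-4\chi(G).
  \]
\end{thmindex}

\subsection{From the sphere to a $3$-manifold}

In Section~\ref{sec:local} we attach to each open subset of
$\partial G\cup O$ a locally constant family of domains of the sphere.
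Plane topology then shows that the index is finite, and that near a
point with $k$ pre-images the multiple points contain a canonical star
with $k$ legs. The finiteness argument is related to Moore's triod
theorem.

Arcs of these stars form a system of partial homeomorphisms which
behaves like a system of isometries of surface type \cite{ch}. In
Section~\ref{sec:surface} we suspend it to get $\Sigma$, and we prove
Poincar\'e duality.

In Section~\ref{sec:geom} we close up the Poincar\'e pair by Davis'
reflection trick \cite{davis}. This plays the role of the doubling used
by Kapovich and Kleiner \cite{kk}, and it allows compressible boundary.
We obtain a hyperbolic $3$-manifold, on whose boundary the leaves of
$\Sigma$ straighten to ending laminations.

\section{Convergence actions}\label{sec:conv}

\subsection{Definitions}\label{sec:def}

A group $G$ of orientation-preserving homeomorphisms of $S^2$ is a
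\textbf{convergence group} if every sequence of distinct elements has a
subsequence $(g_n)$, with points $a,b\in S^2$, such that $g_n\to a$
locally uniformly on $S^2\smallsetminus\{b\}$. The inverses then tend to
$b$ away from $a$. The points $a$ which arise form the \textbf{limit
set} $\Lambda$. Its complement is the \textbf{ordinary set} $O$, on
which $G$ acts properly. See \cite{gm,bowditch}.

The group is \textbf{non-elementary} if $\Lambda$ is infinite. In that
case $\Lambda$ is the only minimal closed invariant set. It is
\textbf{purely loxodromic} if every non-trivial element has infinite
order and exactly two fixed points. A group is \textbf{cubulated} if it
acts properly and cocompactly on a CAT(0) cube complex.

Until Section~\ref{sec:proof} we make the following assumption.
\begin{quote}
  (H) $G$ is a hyperbolic, non-elementary, purely loxodromic
  convergence group of $S^2$, the surface $O/G$ is compact, and
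  $\CQ:\partial G\to S^2$ is continuous and equivariant.
\end{quote}
Since $\partial G$ is minimal, $\CQ(\partial G)=\Lambda$. We fix a
Cayley graph of $G$ and write $\bar G=G\cup\partial G$.

\subsection{Compactifications}

Let $G$ act properly on a locally compact metrizable space $Z$, with
$Z=GK$ for a compact set $K$. Then $\bar Z=Z\sqcup\partial G$ has a
natural compact metrizable topology, in which $g_nk_n\to\xi$ for
$k_n\in K$ exactly when $g_n\to\xi$ in $\bar G$ (see \cite{gerasimov}).
The convergence property of $\bar G$ passes to $\bar Z$:
\begin{equation}\label{eq:conv}
  \text{if }g_n\to\xi\text{ and }g_n\inv\to\eta,\text{ then }
  g_n\to\xi\text{ locally uniformly on }\bar Z\smallsetminus\{\eta\}.
\end{equation}
We write $B=O\sqcup\partial G$ for this compactification of $O$.

\begin{lem}\label{lem:basic}
  \begin{enumerate}
  \item If $g_n\to\xi$ and $g_n\inv\to\eta$, then $g_n\to\CQ(\xi)$
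    locally uniformly on $S^2\smallsetminus\{\CQ(\eta)\}$.
  \item Extended by the identity on $O$, the map $\CQ:B\to S^2$ is
    continuous and onto.
  \item A point with at least two pre-images has trivial stabilizer.
  \end{enumerate}
\end{lem}
\begin{proof}
  Pass to a subsequence with points $a,b$ as in the definition. Choose
  $\zeta\in\partial G\smallsetminus\{\eta\}$ with $\CQ(\zeta)\neq b$.
  Then $a=\lim\CQ(g_n\zeta)=\CQ(\xi)$. The same argument for the
  inverses gives $b=\CQ(\eta)$. This proves (1), and (2) follows since
  compact subsets of $O$ miss $\CQ(\eta)$.

  Let $g\neq1$, with fixed points $g^\pm\in\partial G$. By (1) its two
  fixed points in $S^2$ are $\CQ(g^+)$ and $\CQ(g^-)$, so these are
  distinct. If the fibre of $\CQ(g^+)$ contained a point
  $\zeta\neq g^+$, it would contain $\lim g^{-n}\zeta=g^-$, which is
  impossible. The same applies to $g\inv$, and (3) follows.
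\end{proof}

\subsection{The dual lamination}

The \textbf{dual lamination} of the action is
\[
L=\{(\xi,\eta)\in\partial G\times\partial G\mid \xi\neq\eta,\
\CQ(\xi)=\CQ(\eta)\}.
\]
It is closed in the space of distinct pairs. Its elements are
\textbf{leaves}, and we identify a leaf with its reverse. A point of
$S^2$ is \textbf{multiple} if its fibre has at least two elements. A
multiple point, and each leaf in its fibre, is \textbf{regular} if the
fibre has two elements, and \textbf{singular} otherwise.

A \textbf{sublamination} is a non-empty closed invariant subset of $L$.
The leaves represented by a geodesic through $1$ form a compact set
which meets every orbit. Hence every sublamination contains a minimal
one.

\section{Local structure of the map $\CQ$}\label{sec:local}

\subsection{Domains}

For an open set $V\subseteq B$, let
\[
U(V)=S^2\smallsetminus\CQ(B\smallsetminus V).
\]
This is the open set of points whose whole fibre lies in $V$. It is
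contained in $\CQ(V)$, and disjoint sets $V$ give disjoint sets $U(V)$.
The next lemma assigns a component of $U(V)$ to every $x\in V$, even
when $\CQ(x)\notin U(V)$.

\begin{lem}\label{lem:domains}
  For each open set $V\subseteq B$ there is a locally constant map
  $x\mapsto U(V,x)$ from $V$ to the set of components of $U(V)$, such
  that:
  \begin{enumerate}
  \item if $x\in V'\subseteq V$, then $U(V',x)\subseteq U(V,x)$;
  \item for each $x\in B$ there is a path $\gamma:[0,1]\to S^2$ with
    $\gamma(1)=\CQ(x)$ such that, for every open set $V\ni x$, we have
    $\gamma(t)\in U(V,x)$ for all $t<1$ close enough to $1$.
  \end{enumerate}
  In particular $\CQ(x)$ is accessible from $U(V,x)$, and belongs to it
  if $\CQ(x)\in U(V)$.
\end{lem}
\begin{proof}
  Let $K\subseteq O$ be compact with $GK=O$. Call a closed round disc
  \emph{small} if it has radius $\varepsilon$ and centre in $\Lambda$.
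  Choose $\varepsilon$ so that small discs miss $K$, and so that
  $D\cup sD'\neq S^2$ whenever $D,D'$ are small and $s$ has word length
  at most $1$.

  Let $Z=\CQ(B\smallsetminus V)$. Let $\mathcal N$ be the set of
  $g\in G$ such that $g\inv Z$ lies in a small disc $D$. For
  $g\in\mathcal N$, let $m(g)$ be the component of $U(V)$ which contains
  $g(S^2\smallsetminus D)$. By the choice of $\varepsilon$, it does not
  depend on $D$, and $m$ takes the same value on adjacent elements of
  $\mathcal N$.

  Let $\xi\in V\cap\partial G$. If $g_n\to\xi$ and $g_n\inv\to\eta$,
  then $g_n\inv(B\smallsetminus V)\to\eta$ by \eqref{eq:conv}, and thus
  $g_n\inv Z\to\CQ(\eta)\in\Lambda$. Hence $\mathcal N$ contains all
  elements of $G$ near $\xi$. A geodesic between two elements near $\xi$
  stays near $\xi$, so $m$ is constant near $\xi$. We define
  $U(V,\xi)$ to be this constant. For $x\in V\cap O$ we define $U(V,x)$
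  to be the component of $U(V)$ containing $x$.

  The resulting map is locally constant on $V\cap O$ and on
  $V\cap\partial G$. A point of $O$ near $\xi$ has the form $gk$, with
  $k\in K$ and $g$ near $\xi$, and $gk\in m(g)$ because small discs miss
  $K$. So the map is locally constant on $V$.

  Assertion (1) is clear for $x\in O$. For $x\in\partial G$ it holds
  because a small disc which works for $V'$ also works for $V$.

  For (2), take a decreasing basis $(V_n)$ of open neighbourhoods of
  $x$. The domains $U(V_n,x)\subseteq\CQ(V_n)$ are nested and shrink to
  $\CQ(x)$. Pick a point in each of them, and join the $n$-th point to
  the next one inside $U(V_n,x)$.
\end{proof}

\subsection{Singular points}

\begin{prop}\label{prop:finite}
  The fibres of $\CQ$ are finite, and there are finitely many orbits of
  singular points.
\end{prop}
\begin{proof}
  Let $\Theta$ be the set of triples of distinct points of $\partial G$
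  with the same image. It is closed and invariant in the space of
  distinct triples, on which $G$ acts cocompactly. So
  $\Theta=G\Theta_0$ with $\Theta_0$ compact.

  Let $(\xi_1,\xi_2,\xi_3)\in\Theta$. Choose disjoint open
  neighbourhoods $V_a$ of $\xi_a$, and smaller ones $W_a$ on which
  $U(V_a,\cdot)$ is constant, with value $U_a$. A point of
  $\CQ(W_1)\cap\CQ(W_2)\cap\CQ(W_3)$ lies in none of the three disjoint
  domains $U_a$ and is accessible from each of them. Three such points
  would give an embedding of the graph $K_{3,3}$ in the sphere. Hence
  there are at most two.

  It follows that $\Theta_0$ has finite image $P_0\subseteq S^2$, and
  that $GP_0$ is the set of singular points. Let $p$ be singular. Its
  stabilizer is trivial, so only finitely many $g$ satisfy
  $g\inv p\in P_0$. The triples of distinct points of $\CQ\inv(p)$ thus
  lie in finitely many translates of $\Theta_0$. The points of
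  $\CQ\inv(p)$ are therefore uniformly separated, and there are finitely
  many of them.
\end{proof}

\subsection{Stars}

We use Schoenflies' converse to the Jordan curve theorem
\cite[Chapter~VI]{newman}. It states that a compact subset of $S^2$ is
a simple closed curve if it has exactly two complementary components
and each of its points is accessible from both.

\begin{prop}\label{prop:star}
  Let $p$ be a multiple point with $k$ pre-images. They can be numbered
  $\xi_a$, $a\in\Z/k$, and there are arcs $\ell_a$, $a\in\Z/k$, starting
  at $p$ and otherwise disjoint, with the following property. Given
  disjoint open neighbourhoods $V_a$ of $\xi_a$ in $B$, for all
  $q\neq p$ close enough to $p$:
  \begin{enumerate}
  \item if $q\in\ell_a$, the fibre of $q$ lies in $V_a\cup V_{a+1}$ and
    meets both sets;
  \item if $q$ lies on no $\ell_a$, its fibre lies in a single $V_a$.
  \end{enumerate}
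\end{prop}

We call $\ell_a$ a \textbf{leg} at $p$, and $(\xi_a,\xi_{a+1})$ the
\textbf{leaf of this leg}.

\begin{proof}
  The fibres of points near $p$ lie in any given neighbourhood of
  $\CQ\inv(p)$. So it is enough to treat one choice of the $V_a$. Let
  $U_a=U(V_a,\xi_a)$, and let $W_a$ be a neighbourhood of $\xi_a$ on
  which $U(V_a,\cdot)=U_a$.

  Lemma~\ref{lem:domains} gives an arc $\beta_a\subseteq U_a\cup\{p\}$
  starting at $p$, whose germ lies in $U(V,\xi_a)\cup\{p\}$ for every
  open set $V\ni\xi_a$. By the Schoenflies theorem, after shortening
  these arcs we can find a closed disc $\Delta$ centred at $p$ of which
  they are radii, with $\CQ\inv(\Delta)\subseteq\bigcup W_a$. Number
  them in cyclic order, and let $S_a$ be the open sector from $\beta_a$
  to $\beta_{a+1}$.

  Say that $q\in\Delta$ has \emph{colour} $a$ if its fibre meets $V_a$.
  Such a point is accessible from $U_a$. It belongs to $U_a$ if and only
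  if it has no other colour.

  Choose open sets $V'_a$ with $\xi_a\in V'_a\subseteq V_a$ and
  $\CQ(V'_a)\subseteq\operatorname{int}\Delta$, and let
  $U'_a=U(V'_a,\xi_a)$. This domain lies in
  $U_a\cap\operatorname{int}\Delta$, meets $\beta_a$, and misses $p$ and
  the other radii. It is thus contained in
  $S_{a-1}\cup\beta_a\cup S_a$. By local constancy, in a small enough
  concentric disc $\Delta'$ every point of colour $a$ is accessible from
  $U'_a$. So only the colours $a$ and $a+1$ occur in $S_a\cap\Delta'$.

  The connected set $S_a\cap\Delta'$ meets both of the disjoint open
  sets $U_a$ and $U_{a+1}$. It therefore contains a point $q_a$ with
  both colours. Join $q_a$ by an arc in $U'_a$ to a first point of
  $\beta_a$, and by an arc in $U'_{a+1}$ to a first point of
  $\beta_{a+1}$. Continue along these radii to $p$. We get two arcs from
  $q_a$ to $p$, whose interiors lie in $U_a$ and in $U_{a+1}$
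  respectively. They bound a closed disc $D_a\subseteq\bar S_a$, which
  is a neighbourhood of $p$ in $\bar S_a$.

  For $b\neq a,a+1$, the domain $U_b$ misses $\partial D_a$ and is not
  contained in $D_a$. So no interior point of $D_a$ has colour $b$. Let
  $\ell_a$ be the compact set of points of $D_a$ with both colours $a$
  and $a+1$. Then
  \[
  D_a=\ell_a\sqcup(U_a\cap D_a)\sqcup(U_{a+1}\cap D_a),
  \qquad \ell_a\cap\partial D_a=\{p,q_a\}.
  \]
  The set $U_a\cap D_a$ is connected, because $U_a$ is connected and
  meets $\partial D_a$ in one arc. The same holds for
  $U_{a+1}\cap D_a$.

  Add to $\ell_a$ an arc from $p$ to $q_a$ running outside $D_a$. The
  union has exactly two complementary components, and each of its points
  is accessible from both. It is a simple closed curve, so $\ell_a$ is
  an arc from $p$ to $q_a$. Since $\bigcup D_a$ is a neighbourhood of
  $p$, the proposition follows.
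\end{proof}

\subsection{Minimal sublaminations}

\begin{lem}\label{lem:minimal}
  There are finitely many minimal sublaminations, and each of them
  contains a regular leaf.
\end{lem}
\begin{proof}
  Let $(\eta,\xi)$ be a regular leaf. By Proposition~\ref{prop:star} it
  is a limit of leaves $(\eta_n,\xi_n)$ lying in other fibres, so that
  $\xi_n\neq\xi$. Passing to a subsequence, choose $g_n$ such that
  $g_n\inv(\eta,\xi,\xi_n)$ converges to a triple of distinct points
  $(\eta',\xi',\xi'')$. The element $g_n$ is near the centre of the
  ideal triangle $(\eta,\xi,\xi_n)$, so $g_n\to\xi$. By \eqref{eq:conv},
  $g_n\inv\eta_n$ has the same limit $\eta'$ as $g_n\inv\eta$. As $L$ is
  closed, both $(\eta',\xi')$ and $(\eta',\xi'')$ are leaves. Thus the
  orbit closure of $(\eta,\xi)$ contains a singular leaf.

  Every minimal sublamination therefore contains a singular leaf. By
  Proposition~\ref{prop:finite} there are finitely many minimal
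  sublaminations.

  Suppose that one of them is countable. By Baire's theorem it has an
  isolated leaf, so it is a single closed discrete orbit. Only finitely
  many of its leaves then pass through $1$, and so each leaf has
  infinite stabilizer. This contradicts Lemma~\ref{lem:basic}(3). Since
  there are only countably many singular leaves, the second assertion
  follows.
\end{proof}

\section{The boundary surface}\label{sec:surface}

\subsection{Transversals}

Choose equivariantly a \textbf{centre} $c(q)\in G$ for each singular
point $q$. By Proposition~\ref{prop:finite} there is a constant $C$ such
that every geodesic between two points of $\CQ\inv(q)$ passes within $C$
of $c(q)$. We take $C$ large compared with the hyperbolicity constant,
and we let $R=100C$.

Let $L_1,\dots,L_r$ be the minimal sublaminations. In $L_j$ choose a
regular leaf represented by a geodesic through $1$, and let
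$p_j\in S^2$ be its image. The points $p_j$ lie in distinct orbits.
Choose open neighbourhoods $V_j^0,V_j^1\subseteq B$ of the two ends of
this leaf, with disjoint closures, so small that:
\begin{itemize}
\item[(T1)] every bi-infinite geodesic from $V_j^0$ to $V_j^1$ passes
  within $C$ of $1$;
\item[(T2)] a bi-infinite geodesic with both ends in $V_j^0$, one with
  both ends in $V_j^1$, and the vertex $1$ are always pairwise more than
  $R$ apart.
\end{itemize}
Let $\alpha_j$ be a closed arc formed by initial segments of the two
legs at $p_j$. The stabilizer of $p_j$ is trivial and there are only
countably many singular points. So, taking these segments short, we can
arrange that:
\begin{itemize}
\item[(T3)] the fibre of each point of $\alpha_j$ lies in
  $V_j^0\cup V_j^1$ and meets both sets; near each of its interior
  points, $\alpha_j$ is the set of all points whose fibre meets both;
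\item[(T4)] $g\alpha_j\cap\alpha_l=\emptyset$ for $|g|\leq R$, unless
  $g=1$ and $j=l$;
\item[(T5)] the $2r$ endpoints of the $\alpha_j$ are regular and lie in
  distinct orbits.
\end{itemize}

A \textbf{mark} is a pair $\mu=(g,j)$. It has a \textbf{location} $g$,
an arc $\alpha_\mu=g\alpha_j$, and two sets $V_\mu^i=gV_j^i$. It is a
\textbf{mark of} $q$ if $q\in\alpha_\mu$. A leaf in the fibre of $q$
\textbf{crosses} a mark $\mu$ of $q$ if it has one end in each
$V_\mu^i$.

By (T4), the locations of the marks of $q$ are more than $R$ apart. By
(T1), a leaf passes within $C$ of the location of each mark that it
crosses. So these marks are linearly ordered along the leaf.

If $q$ is regular, its leaf crosses all its marks. Suppose that $q$ is
singular, with fibre $\{\xi_a\}$. By (T2), each mark of $q$ separates
one point $\xi_a$ from all the others, and is located more than $R-C$
from $c(q)$. It then lies along the ray from $c(q)$ to $\xi_a$. The leaf
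$(\xi_a,\xi_b)$ crosses exactly the marks on the rays to $\xi_a$ and to
$\xi_b$.

Proposition~\ref{prop:star} and (T3) describe the arc of a mark $\mu$
near each point $q\in\alpha_\mu$. If $q$ is an interior point, the germ
of $\alpha_\mu$ is the union of the two legs at $q$ whose leaves cross
$\mu$. If $q$ is an endpoint, the germ is one of the two legs at $q$.

\begin{lem}\label{lem:gaps}
  There is a constant $D$ with the following property. Every vertex on a
  geodesic representing a leaf $(\xi,\eta)$ is within $D$ of the
  location of a mark $\mu$ crossed by this leaf, with $\CQ(\xi)$
  interior to $\alpha_\mu$.
\end{lem}
\begin{proof}
  By (T3), the leaves which cross a given mark at an interior point form
  an open subset of $L$. The union of these open sets is invariant and
  meets every minimal sublamination, so it is all of $L$. Finitely many
  of them cover the compact set of leaves through $1$.
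\end{proof}

\subsection{Suspension}

Each mark $\mu$ has two \textbf{sides} $(\mu,0)$ and $(\mu,1)$. Let
$q\in\alpha_\mu$, and take a leaf in the fibre of $q$ which crosses
$\mu$. Follow it from $\mu$ towards its end in $V_\mu^i$, up to the next
mark $\nu$ that it crosses. We say that, over $q$, the side $(\mu,i)$
\textbf{faces} the side of $\nu$ which points back to $\mu$. This
relation is symmetric. By Lemma~\ref{lem:gaps}, the distance between the
locations of $\mu$ and $\nu$ is uniformly bounded.

Over a given point a side faces exactly one side, with one exception. If
$q$ is singular with $k$ pre-images, the inner sides of the first marks
on its $k$ rays all face each other.

\begin{lem}\label{lem:holonomy}
  Let $\ell$ be a leg at $q$. Order along the leaf of $\ell$ the marks
  whose arcs contain the germ of $\ell$. If $\mu$ and $\nu$ are
  consecutive in this list, then their sides which point towards each
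  other face each other, and no other side, over all
  $q'\in\ell\smallsetminus\{q\}$ close enough to $q$.
\end{lem}
\begin{proof}
  Take a ball about the location of $\mu$, of radius much larger than
  $D$ and $R$. It contains the locations of finitely many marks. The arc
  of each of them either contains the germ of $\ell$ or meets this germ
  at most in $q$. So, for $q'$ close to $q$, the marks of $q'$ located in
  the ball are those of the list.

  The fibre of $q'$ lies in arbitrarily small neighbourhoods of the two
  ends of the leaf of $\ell$. Hence the centre of $q'$, if there is one,
  is outside the ball. Moreover the leaves over $q'$ which cross $\mu$
  follow the leaf of $\ell$ throughout the ball. They cross these marks
  in the same order.
\end{proof}

For each mark $\mu$, take the bigon obtained from
$\alpha_\mu\times[0,1]$ by collapsing each of the two segments
$\{q\}\times[0,1]$, $q\in\partial\alpha_\mu$, to a point. We identify
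the side $(\mu,i)$ with $\alpha_\mu\times\{i\}$.

Place a corner on this side over each point $q$ of the following kinds:
$q$ is an endpoint of $\alpha_\mu$; or the side faces several sides over
$q$; or it faces a mark whose arc has $q$ as an endpoint. There are
finitely many corners. Indeed, only finitely many marks and centres are
located within a bounded distance of $\mu$.

By Lemma~\ref{lem:holonomy}, the side which is faced is constant on each
open arc between consecutive corners. This open arc of $S^2$ also lies
between consecutive corners of the other side. Glue the two closed edges
by $(q,i)\sim(q,i')$. Let $\tilde\Sigma$ be the resulting space, and let
$\pi:\tilde\Sigma\to S^2$ be the map $(q,t)\mapsto q$.

\begin{prop}\label{prop:surface}
  The space $\tilde\Sigma$ is a surface without boundary, on which $G$
  acts freely, properly and cocompactly. The equivariant map $\pi$ has
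  the following properties.
  \begin{enumerate}
  \item Its image is the set of multiple points. If $q$ has $k\geq2$
    pre-images under $\CQ$, then $T_q=\pi\inv(q)$ is a union of $k$ rays
    with a common origin, which converge to the $k$ points of
    $\CQ\inv(q)$.
  \item The locations of the successive marks along any line in any
    $T_q$ form a quasi-geodesic of $G$, with uniform constants.
  \item For each component $S$ of $\Sigma=\tilde\Sigma/G$, we have
    $-2\chi(S)=\sum(k-2)$. The sum is over the orbits of singular points
    $q$ such that $T_q$ projects into $S$.
  \end{enumerate}
\end{prop}
\begin{proof}
  The edges of the polygons are glued in pairs.
  Lemma~\ref{lem:holonomy} gives the cycles of corners, which are of two
  kinds.

  Let $q$ be singular. Along the leg $\ell_a$, the first mark on the ray
  to $\xi_a$ is glued to the first mark on the ray to $\xi_{a+1}$. So
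  the $k$ corners over $q$ form one cycle.

  Let $q$ be an endpoint of $\alpha_\nu$. By (T5), $q$ is regular and
  $\nu$ is the only such mark. Let $\mu$ and $\mu'$ be the neighbours of
  $\nu$ on the leaf of $q$. Along one leg $\mu$ is glued to $\mu'$, and
  along the other both are glued to $\nu$. So there is one cycle of
  three corners over $q$.

  All cycles are finite, and hence $\tilde\Sigma$ is a surface. The
  group $G$ permutes the bigons freely with $r$ orbits, and each bigon
  meets finitely many others. The action is therefore proper and
  cocompact. It is free because $G$ is torsion-free.

  The fibre $T_q$ is the concatenation, in their order, of the segments
  $\{q\}\times[0,1]$ of the marks of $q$. With Lemma~\ref{lem:gaps} this
  gives (1) and (2).

  Suppose that $S$ contains $f$ bigons and $s$ singular vertices. It has
  $s+2f$ vertices and $\sum k+6f$ corners, and half as many edges as
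  corners. Thus $\chi(S)=s-\frac12\sum k$, which is (3).
\end{proof}

\subsection{Duality and the index}

Let $Y=O\sqcup\tilde\Sigma$, and let $F=Y/G$. The latter is a closed
surface, possibly empty or disconnected. Define
\[
\hat\CQ:\bar Y=Y\sqcup\partial G\to S^2
\]
to be $\CQ$ on $B$ and $\pi$ on $\tilde\Sigma$.

\begin{lem}\label{lem:sphere}
  The map $\hat\CQ$ is continuous and induces an isomorphism in \v Cech
  cohomology.
\end{lem}
\begin{proof}
  Let $g_n\to\xi$ and $g_n\inv\to\eta$. One of the sets
  $\bar{V_j^0},\bar{V_j^1}$ misses $\eta$, and its image under $\CQ$
  contains $\alpha_j$. By \eqref{eq:conv}, $g_n\alpha_j\to\CQ(\xi)$.
  This proves continuity at the points of $\partial G$.

  The map is onto. Each fibre is a point or a compact star
  $T_q\cup\CQ\inv(q)$. The Vietoris--Begle theorem applies.
\end{proof}

The covering $Y\to F$ is classified by a map from $F$ to a finite
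$K(G,1)$, for instance the quotient of a Rips complex. Let $X$ be its
mapping cylinder. Then $X$ is a finite aspherical complex, it contains
$F$ with a collar, and the pre-image of $F$ in $\tilde X$ is $Y$.

\begin{thm}\label{thm:index}
  Under assumption \emph{(H)}, the pair $(X,F)$ is an aspherical
  oriented Poincar\'e pair of dimension $3$, with fundamental group $G$
  and boundary $F=O/G\sqcup\Sigma$. Moreover
  \[
  \iq(G)=-2\chi(\Sigma)=2\chi(O/G)-4\chi(G).
  \]
\end{thm}
\begin{proof}
  The compactified Rips complex is contractible \cite{bm}. The space
  $\tilde X\sqcup\partial G$ deformation retracts onto it. By
  Lemma~\ref{lem:sphere},
  \[
  H^n(X,F;\Z G)=H^n_c(\tilde X,Y)
  =\check H^n(\tilde X\sqcup\partial G,\bar Y)
  \cong\tilde H^{n-1}(S^2).
  \]
  This group is $\Z$ for $n=3$ and is zero otherwise. The action of $G$
  on it is trivial, as $G$ preserves the orientation of $S^2$.

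  Let $C_*=C_*(\tilde X,Y)$, a finite free complex over $\Z G$. Its
  shifted dual $C^{3-*}$ has homology $\Z$ in degree $0$ only. So it is
  chain homotopy equivalent to the free resolution $C_*(\tilde X)$.
  Homotopy classes of chain maps $C^{3-*}\to C_*(\tilde X)$ form the
  group
  \[
  H_3\bigl(C_*\otimes_{\Z G}C_*(\tilde X)\bigr)\cong H_3(X,F;\Z),
  \]
  where a class $z$ corresponds to the cap product with $z$. Hence there
  is a class $z$ which induces isomorphisms
  $H^n(X,F;A)\cong H_{3-n}(X;A)$ for all $G$-modules $A$. By dualizing,
  it also induces isomorphisms $H^n(X;A)\cong H_{3-n}(X,F;A)$.

  By the five lemma, the cap product with $\partial z$ maps
  $H^0(F;\Z)$ isomorphically onto $H_2(F;\Z)$. So $F$ is orientable and
  $\partial z$ is a fundamental class of $F$. Thus $(X,F)$ is an
  oriented Poincar\'e pair \cite{wall}.

  Duality gives $\chi(F)=2\chi(X)=2\chi(G)$. The formula now follows
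  from Proposition~\ref{prop:surface}(3).
\end{proof}

\section{Geometrization}\label{sec:geom}

\subsection{Reflections}

Cannon's conjecture states that a hyperbolic group with boundary $S^2$
acts properly and cocompactly by isometries on $\HH^3$. This is the main
theorem of \cite{cannon}. For virtually cubulated groups it follows from
the theorem of Markovic and Ha\"issinsky \cite{markovic,haissinsky},
which provides a cocompact Kleinian subgroup of finite index, together
with Mostow rigidity.

\begin{prop}\label{prop:manifold}
  Assume \emph{(H)}, and assume that $G$ is cubulated or that Cannon's
  conjecture holds. Then there is a compact orientable hyperbolic
  $3$-manifold $M$ with convex boundary and fundamental group $G$, such
  that $\partial\tilde M$ is equivariantly homeomorphic to $Y$.
\end{prop}
\begin{proof}
  \emph{The reflection group.} Every closed surface has a flag
  triangulation without squares, that is, without induced cycles of
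  length $4$ (see \cite{ps}). Choose one on $F$. Its lift to $Y$ is again
  flag and without squares. Let $W$ be the right-angled Coxeter group
  with one generator $s_v$ for each vertex $v$ of $Y$, two generators
  commuting when the vertices are adjacent. Let
  \[
  \Gamma=W\rtimes G .
  \]
  The finite subgroups of $\Gamma$ lie in $W$, since $G$ is
  torsion-free.

  Use the dual cells of the vertices of $Y$ as mirrors on $\tilde X$, and
  form the space $\CU=(W\times\tilde X)/{\sim}$ of the reflection trick
  \cite[Chapter~11]{davis}. The group $\Gamma$ acts on it properly and
  cocompactly, and $\CU/W=\tilde X$. Since $\tilde X$ is contractible,
  $\CU$ is $W$-equivariantly homotopy equivalent to the Davis complex of
  $W$. Hence every finite subgroup of $\Gamma$ has a contractible fixed
  set in $\CU$. In other words, $\CU$ is a classifying space for proper
  actions of $\Gamma$.

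  Let $\Gamma_0$ be the kernel of the natural map
  $\Gamma\to(\Z/2)^{F^{(0)}}$. It has finite index and acts freely on
  $\CU$. In $\CU/\Gamma_0$, the copies of the collar of $F$ form a
  compact $3$-manifold, and the rest consists of copies of $X$ glued to
  its boundary along $F$. By Theorem~\ref{thm:index} and Wall's gluing
  theorem \cite{wall}, $\CU/\Gamma_0$ is a Poincar\'e complex. Thus
  $\Gamma_0$ is a Poincar\'e duality group of dimension $3$.

  \smallskip
  \emph{The group $\Gamma$ is hyperbolic.} It has a finite presentation
  relative to $G$. There is one generator $s_v$ for each orbit of
  vertices, and there are relators $s_v^2$ and $[s_v,gs_wg\inv]$, one
  for each orbit of vertices or edges. A word of relative length $n$
  representing $1$ can be rewritten, without using these relators, as a
  word of length at most $n$ in the generators of $W$.

  The Davis complex of $W$ is a cube complex of dimension at most $3$,
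  whose vertex links are isomorphic to $Y$. As $Y$ has no squares, it
  carries a CAT($-1$) metric with finitely many shapes of cells
  \cite[Chapter~12 and Appendix~I]{davis}. So it satisfies a linear
  isoperimetric inequality, and the relative Dehn function of $\Gamma$
  is linear. This means that $\Gamma$ is hyperbolic relative to $G$.
  Since $G$ is hyperbolic, $\Gamma$ is hyperbolic and $G$ is quasiconvex
  in it \cite{osin}.

  A hyperbolic Poincar\'e duality group of dimension $3$ has boundary
  $S^2$ \cite{bm,bestvina}. Hence $\partial\Gamma\cong S^2$.

  \smallskip
  \emph{The group $\Gamma$ acts on $\HH^3$.} If Cannon's conjecture
  holds, $\Gamma$ acts properly and cocompactly on $\HH^3$. Suppose
  instead that $G$ is cubulated. It is then virtually special
  \cite{agol}. The group $\Gamma$ acts cocompactly on the Davis cube
  complex of $W$, and the cell stabilizers are finite or conjugate to
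  $G$. Groves and Manning \cite{grm} proved that a hyperbolic group
  acting cocompactly on a CAT(0) cube complex, with quasiconvex and
  virtually special cell stabilizers, is virtually special. So $\Gamma$
  is virtually cubulated, and again it acts properly and cocompactly on
  $\HH^3$.

  The kernel of this action is a finite normal subgroup. It lies in the
  subgroup of $W$ generated by the vertices of some simplex $\sigma$,
  and hence in the one generated by the vertices of $g\sigma$, for each
  $g\in G$. So it is trivial.

  The involution $s_v$ commutes with the subgroup generated by the link
  of $v$. This link is a cycle of length at least $5$, so the subgroup
  contains a free group of rank $2$. It acts properly on the fixed set
  of $s_v$, which is therefore a plane. Thus $W$ acts on $\HH^3$ as a
  discrete group generated by reflections.

  \smallskip
  \emph{The manifold.} The quotient $P=\HH^3/W$ is a convex polyhedron,
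  and $\partial P$ is the image of the set of points with non-trivial
  stabilizer. The group $G=\Gamma/W$ acts on $P$ freely and cocompactly
  by isometries. Let $M=P/G$.

  Both $\CU$ and $\HH^3$ classify proper actions of $\Gamma$, so they
  are equivariantly homotopy equivalent. Equivariant maps and homotopies
  preserve the sets of points with non-trivial stabilizer. Dividing by
  $W$, we get a $G$-equivariant homotopy equivalence of pairs
  $(\tilde X,Y)\to(P,\partial P)$. In particular $M$ is orientable. The
  induced homotopy equivalence $F\to\partial M$ between closed surfaces
  is homotopic to a homeomorphism. This homeomorphism lifts to an
  equivariant one from $Y$ to $\partial P=\partial\tilde M$.
\end{proof}

\subsection{Ending laminations}

We now identify $\partial M$ with $O/G\sqcup\Sigma$. The manifold $M$ is
irreducible and $G$ is a non-elementary hyperbolic group. So each
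component of $\partial M$ has genus at least $2$. We give it a
hyperbolic metric.

\begin{prop}\label{prop:laminations}
  Each component $S$ of $\Sigma$ carries a minimal filling geodesic
  lamination $\lambda_S$, and the following hold.
  \begin{enumerate}
  \item The lifts to $\tilde M$ of the leaves of $\lambda_S$, and of the
    diagonals of its complementary polygons, are quasi-geodesics.
  \item The pairs of ends of the lifted leaves of all the $\lambda_S$
    generate the equivalence relation $\CQ(\xi)=\CQ(\eta)$ on
    $\partial G$.
  \item The lifts to $\partial\tilde M$ of the complementary polygons
    correspond bijectively to the singular points $q$. The polygon of
    $q$ has vertex set $\CQ\inv(q)$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Lift to the universal cover $\HH^2$ of $S$ the trees $T_q$ which
  project into $S$. The lifts are pairwise disjoint. The map
  $\HH^2\to\tilde M$ is coarsely Lipschitz. By
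  Proposition~\ref{prop:surface}(2), the lines in these trees are
  therefore uniform quasi-geodesics in $\HH^2$ as well as in $\tilde M$.

  Straighten the regular lines to geodesics of $\HH^2$. These geodesics
  do not cross, and we let $\lambda_S$ be the lamination given by the
  closure of their union. Its leaves map to uniform quasi-geodesics of
  $\tilde M$. Their pairs of ends belong to $L$, because $L$ is closed.

  Let $\ell$ be a leg at $q$. By Lemma~\ref{lem:holonomy}, the line of
  $T_q$ which corresponds to the leaf of $\ell$ is a limit of lines
  $T_{q'}$ with $q'\in\ell\smallsetminus\{q\}$ regular. These have other
  ends in $\partial G$, and so they straighten to other geodesics. It
  follows that $\lambda_S$ has no isolated leaf.

  It also follows that, for $q$ singular, each lift of $T_q$ spans an
  ideal $k$-gon whose sides are leaves of $\lambda_S$. Any other lifted
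  tree lies in one sector of the complement of this lift. So no leaf
  enters the polygon, and distinct lifts give polygons with disjoint
  interiors.

  By Proposition~\ref{prop:surface}(3), these polygons have total area
  $\pi\sum(k-2)=-2\pi\chi(S)$ in $S$. This is the area of $S$, so there
  is no other complementary region. A geodesic lamination without
  isolated leaves, whose complementary regions are ideal polygons, is
  minimal and filling \cite{cb}.

  This proves (3). It also proves (1), since a diagonal stays at bounded
  distance from a line in some $T_q$. Finally, the two points of a
  regular fibre are the ends of a leaf, and the points of a singular
  fibre are joined by the sides of its polygon. This gives (2).
\end{proof}

We use two theorems on Kleinian groups. A \emph{meridian} is an
essential simple closed curve in $\partial M$ which bounds a disc in
$M$.

\begin{thm}[Namazi--Souto \cite{ns}, Ohshika \cite{ohshika}]
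  \label{thm:realize}
  Let $M$ be a compact orientable hyperbolizable $3$-manifold whose
  boundary components have genus at least $2$. Give each of them either
  a conformal structure or a minimal filling lamination. Assume that:
  \begin{enumerate}
  \item none of the laminations is contained in a Hausdorff limit of
    meridians (this is the Masur domain condition);
  \item if $M$ is an interval bundle over a closed surface and all
    boundary components carry laminations, then the projection of these
    laminations to the base has transverse self-intersections.
  \end{enumerate}
  Then there is a Kleinian group without parabolics whose quotient has
  compact core $M$ and these end invariants.
\end{thm}

\begin{thm}[Mj \cite{mj}]\label{thm:mj}
  Let $G$ be a finitely generated, non-elementary, torsion-free Kleinian
  group without parabolics. There is a continuous equivariant map from
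  $\partial G$ onto its limit set. The fibres of this map are the classes
  of the equivalence relation generated by the pairs of ends of the
  lifted leaves of the ending laminations.
\end{thm}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{thm}\label{thm:main}
  Let $G$ be a finitely generated, non-elementary, purely loxodromic
  convergence group of $S^2$, with ordinary set $O$. Then $G$ is
  topologically conjugate to a Kleinian group if and only if
  \begin{enumerate}
  \item $G$ is hyperbolic and cubulated,
  \item $O/G$ is compact (possibly empty), and
  \item there is a continuous equivariant map $\CQ:\partial G\to S^2$.
  \end{enumerate}
  Cannon's conjecture implies that the word ``cubulated'' can be
  deleted.
\end{thm}
\begin{proof}
  Suppose that $G$ is Kleinian. By Scott's core theorem and Thurston's
  hyperbolization theorem, it is isomorphic to a convex cocompact
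  Kleinian group. So it is hyperbolic and cubulated (see
  \cite{haissinsky}). Condition (2) is Ahlfors' finiteness theorem, and
  condition (3) is Theorem~\ref{thm:mj}.

  Conversely, assume (H), and assume that $G$ is cubulated or that
  Cannon's conjecture holds. Let $M$ be given by
  Proposition~\ref{prop:manifold}. Give the components of $O/G$ any
  conformal structures, and the components of $\Sigma$ the laminations
  $\lambda_S$. We check the two hypotheses of Theorem~\ref{thm:realize}.

  By the criterion of Casson and Otal \cite[Theorem~B.1]{lecuire}, a
  Hausdorff limit of meridians contains a homoclinic leaf. A lift of
  such a leaf contains pairs of points which are arbitrarily far apart
  along the leaf, but at bounded distance in $\tilde M$. If the limit
  contained $\lambda_S$, this leaf would be a leaf or a diagonal of
  $\lambda_S$. That contradicts Proposition~\ref{prop:laminations}(1).

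  Suppose that the second hypothesis fails. Then
  $\tilde M=\HH^2\times[0,1]$, and the two boundary planes carry
  laminations which do not cross. As these laminations are minimal and
  filling on the boundary of $M$, they coincide. Two distinct polygons
  of $\partial\tilde M$ then have the same vertices in $\partial G$.
  That contradicts Proposition~\ref{prop:laminations}(3).

  We obtain a discrete faithful representation
  $\rho:G\to\mathrm{PSL}_2(\mathbb C)$ without parabolics, with these
  end invariants. Its conformal boundary is the part $O/G$ of
  $\partial M$. So there is an equivariant homeomorphism from $O$ to the
  ordinary set of $\rho(G)$. By Theorem~\ref{thm:mj} and
  Lemma~\ref{lem:basic}(2), it combines with the Cannon--Thurston map of
  $\rho$ into a continuous equivariant surjection
  \[
  \CQ_\rho:B\to\hat{\mathbb C}.
  \]

  By Theorem~\ref{thm:mj} and Proposition~\ref{prop:laminations}(2), the
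  maps $\CQ_\rho$ and $\CQ$ have the same fibres. Both are quotient maps
  of the compact space $B$. Hence there is a homeomorphism
  $h:S^2\to\hat{\mathbb C}$ with $h\circ\CQ=\CQ_\rho$, and it conjugates
  $G$ to $\rho(G)$.
\end{proof}

\subsection{Consequences}

Let $G$ be a non-elementary torsion-free hyperbolic group, and let
$\sim$ be a closed invariant equivalence relation on $\partial G$ with
$g^+\not\sim g^-$ for all $g\neq1$. By \eqref{eq:conv}, the action on
$\partial G/{\sim}$ has the convergence property. It is minimal, and
each non-trivial element has exactly two fixed points. So if the quotient
is a sphere on which $G$ preserves the orientation, then (H) holds with
$O=\emptyset$.

\begin{cor}\label{cor:free}
  Let $\sim$ be a closed $\FN$-invariant equivalence relation on
  $\partial\FN$, $N\geq2$, which does not identify the two fixed
  points of any non-trivial element. The following are equivalent:
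  \begin{enumerate}
  \item $\partial\FN/{\sim}$ is a $2$-sphere on which $\FN$ preserves
    the orientation;
  \item $\sim$ is generated by the ending lamination of a degenerate
    handlebody group without parabolics.
  \end{enumerate}
  In that case the $\CQ$-index equals $4N-4$.
\end{cor}
\begin{proof}
  Free groups are cubulated, and a compact orientable irreducible
  $3$-manifold with non-trivial free fundamental group is a handlebody.
  So (1) implies (2) by the proof of Theorem~\ref{thm:main}. A degenerate
  handlebody group without parabolics has the whole sphere as its limit
  set, so (2) implies (1) by Theorem~\ref{thm:mj}. The index is given by
  Theorem~\ref{thm:index}.
\end{proof}

\begin{cor}\label{cor:rigid}
  Let $G$ be a finitely generated purely loxodromic Kleinian group whose
  limit set is $\hat{\mathbb C}$. Let $G$ also act on $S^2$ by
  homeomorphisms, and let $f:\hat{\mathbb C}\to S^2$ be a continuous
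  equivariant surjection. If $f$ separates the two fixed points of every
  non-trivial element, then $f$ is a homeomorphism.
\end{cor}
\begin{proof}
  Passing to a subgroup of index at most $2$, we may assume that $G$
  preserves the orientation of $S^2$. Let $\CQ$ be the Cannon--Thurston
  map of $G$. Both $\CQ$ and $\CQ'=f\circ\CQ$ satisfy (H), and both have
  index $-4\chi(G)$.

  Each fibre of $\CQ'$ is a union of fibres of $\CQ$. These lie in
  distinct orbits, by Lemma~\ref{lem:basic}(3). If a singular fibre of
  $\CQ'$ contained more than one of them, the index of $\CQ'$ would
  exceed that of $\CQ$. So the two maps have the same singular fibres.

  By Proposition~\ref{prop:laminations}, the singular leaves are dense
  in the dual lamination of $\CQ'$. Hence the two dual laminations
  coincide, and $f$ is injective.
\end{proof}

\section{Memo: trees and spheres}

The table compares the two kinds of quotient of $\partial\FN$, for
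laminations without periodic leaves. The first column recalls results of
\cite{ch}. The second sums up Theorem~\ref{thm:index} and
Corollary~\ref{cor:free}.

\medskip
\begin{center}
\begin{tabular}{|l||c|c|}
\hline
& \textbf{tree} & \textbf{sphere}\\
\hline\hline
quotient of $\partial\FN$ & compactified $\R$-tree & oriented $S^2$\\
\hline
geometry & isometric action, & Kleinian group,\\
& given in advance & forced by the topology\\
\hline
transversal & compact heart & finitely many arcs\\
\hline
suspension & band complex & boundary of a handlebody\\
\hline
$\CQ$-index & at most $2N-2$ & exactly $4N-4$\\
\hline
\end{tabular}
\end{center}

\end{document}
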